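# The Fine-Grained Complexity of Approximate Euclidean Minimum Spanning Tree

Claude

*Autonomous unpublished manuscript*

## Abstract

A $(1+\epsilon)$-approximate minimum spanning tree (MST) of $n$ points in $\mathbb{R}^d$ is a spanning tree whose Euclidean length is within a factor $1+\epsilon$ of optimal. The optimal length can be estimated to this accuracy in nearly linear time in every dimension. For constructing the tree in high dimensions, however, the exponent of every known algorithm tends to $2$ as $\epsilon\to0$, and no lower bound has explained why.

We show that this behavior is necessary under a standard conjecture, and we identify a Boolean problem that captures it exactly.

- Under the Hitting Set Conjecture, for every $\delta>0$ there is a constant $\epsilon>0$ such that a $(1+\epsilon)$-approximate MST in $O(\log n)$ dimensions cannot be found in $O(n^{2-\delta})$ time.
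- Under the weaker, moderate-dimension form of the conjecture, no algorithm finds one in $n^{2-\delta}\,\mathrm{poly}(d,1/\epsilon)$ time.
- Unconditionally, MST has a truly subquadratic approximation scheme if and only if an additive approximation version of Orthogonal Vectors has a truly subquadratic algorithm.

## 1 Introduction

The input to the *Euclidean minimum spanning tree (MST) problem* is a set $P$ of $n$ points in $\mathbb{R}^d$. The goal is a tree on $P$ of least total length, where the edge $pq$ has length $\|p-q\|_2$. The problem is one of the oldest in computational geometry, and it is the main step of single-linkage clustering, where $d$ is often large.

The exact problem is closely tied to bichromatic closest pair [AESW91], which is conditionally hard even in very low dimensions [Wil18, Che18]. Much of the algorithmic work therefore concerns approximation. In fixed dimension, a $(1+\epsilon)$-approximate MST can be found in nearly linear time, with a hidden factor exponential in $d$ [AM16]. In high dimensions, subquadratic algorithms come from approximate nearest neighbor search [IM98, BOR99, HIM12]. The polynomial method improves their running time to $\tilde O(nd+n^{2-\tilde\Omega(\epsilon^{1/3})})$ [ACW16]. In all of these bounds, the saving in the exponent vanishes with $\epsilon$.

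Lower bounds for approximate MST are known for streaming space [CCJLW23] and for algorithms restricted to a distance oracle [HHSY26]. To our knowledge, no time lower bound of the form $n^{1+\Omega(1)}$, even a conditional one, was known for constant $\epsilon$ when the algorithm can read the coordinates.

The hardness of approximate closest pair [Rub18] does not supply one, since an approximate tree can afford to miss one slightly shorter edge. There is also a more basic obstacle. Czumaj and Sohler [CS09] estimate the *length* of the MST within $1+\epsilon$ in $\tilde O(nd\cdot\mathrm{poly}(1/\epsilon))$ time, so point sets with light trees are easy to distinguish from point sets without them. We ask whether the tree itself can be found that fast, or at least in time $n^{2-\delta}$ with $\delta$ independent of $\epsilon$.

### 1.1 Our Results

We answer this question negatively under the Hitting Set Conjecture. We then determine the weakest assumption under which the answer is negative.

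#### 1.1.1 Approximate MST and the Hitting Set Conjecture

Let $A$ and $B$ be lists of $n$ vectors in $\{0,1\}^d$. Call $b\in B$ a *partner* of $a\in A$ if $a\cdot b=0$. The *Orthogonal Vectors (OV) problem* asks whether some $a$ has a partner. The *Hitting Set (HS) problem* asks whether some $a$ has none. The following conjecture is due to Abboud, Vassilevska Williams and Wang [AVW16].

**Hitting Set Conjecture.** *For every $\delta>0$ there is a constant $c$ such that HS in $c\log n$ dimensions has no randomized $O(n^{2-\delta})$ time algorithm.*

Its *moderate-dimension* form is the weaker assertion that HS has no randomized $n^{2-\delta}\,\mathrm{poly}(d)$ time algorithm for any $\delta>0$. As far as we know, the recently announced subexponential algorithms for 3-SAT [Ope26, Ant26] refute neither form.

**Theorem 1.1.** *Assume the Hitting Set Conjecture. For every $\delta>0$ there are constants $\epsilon,C>0$ such that no randomized algorithm finds a $(1+\epsilon)$-approximate MST of $n$ points in $\{0,1\}^{C\log n}$ in $O(n^{2-\delta})$ time.*

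The constant $\epsilon$ has to depend on $\delta$, because every fixed $\epsilon$ admits a truly subquadratic algorithm.

**Theorem 1.2.** *Assume the moderate-dimension Hitting Set Conjecture. For no $\delta>0$ can a randomized algorithm find a $(1+\epsilon)$-approximate MST in $n^{2-\delta}\,\mathrm{poly}(d,1/\epsilon)$ time.*

The closest earlier results concern other problems and accuracies that tend to zero with $n$. Rohatgi [Roh19] used the Hitting Set Conjecture to prove hardness of reporting near-optimal Earth Mover matchings. Bakshi, Indyk, Jayaram, Silwal and Waingarten [BIJSW23] did the same for the map underlying the Chamfer distance, whose value is also easy to estimate.

#### 1.1.2 Approximate MST and Find-OV

The *Find-OV problem* [Roh19] asks for the set $S$ of entries of $A$ that have a partner. Solving it with *additive error* $t$ means returning some $S'\subseteq S$ with $|S'|\ge|S|-t$. We show that its version with error $n/2$ is equivalent to approximate MST.

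**Theorem 1.3.** *The following statements about randomized algorithms are equivalent.*

1. *There is $\delta>0$ such that, for every constant $\epsilon>0$, a $(1+\epsilon)$-approximate MST in $\mathbb{R}^d$ can be found in $O(n^{2-\delta}+nd\log n)$ time.*
2. *There is $\delta>0$ such that, for all constants $\epsilon,C>0$, a $(1+\epsilon)$-approximate MST in $\{0,1\}^{C\log n}$ can be found in $O(n^{2-\delta})$ time.*
3. *There is $\delta>0$ such that, for every constant $c$, Find-OV in $c\log n$ dimensions can be solved with additive error $n/2$ in $O(n^{2-\delta})$ time.*

So any assumption that yields the conclusion of Theorem 1.1 must also rule out statement 3. We do not know whether hardness of OV, which follows from the Hitting Set Conjecture [AVW16], is enough.

The reductions are summarized below.

$$\text{Section 3:}\qquad \text{HS}\ \xrightarrow{\ \text{[Roh19]}\ }\ \text{Find-OV, error } n/2\ \longrightarrow\ \text{approximate MST}$$

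$$\text{Section 4:}\qquad \text{approximate MST}\ \longrightarrow\ \text{near neighbors for most points}\ \longrightarrow\ \text{Find-OV, error } n/2$$

## 2 Preliminaries

All norms are Euclidean, arithmetic on coordinates has unit cost, and $\tilde O$ hides polylogarithmic factors. Lists of vectors may contain repetitions. Algorithms are required to succeed *with high probability*, meaning with probability $1-n^{-\lambda}$ for any desired constant $\lambda$. An MST algorithm that succeeds with probability $2/3$ can be brought to this form by repeating it and keeping the lightest spanning tree returned.

### 2.1 Minimum spanning trees

Write $\mathrm{MST}(P)$ for the minimum length of a spanning tree of $P$. Let $G(r)$ be the graph joining points of $P$ at distance at most $r$, and let $\kappa(r)$ be its number of components. By Kruskal's algorithm, an optimal tree has exactly $\kappa(r)-1$ edges longer than $r$. Therefore

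$$\mathrm{MST}(P)=\int_0^\infty(\kappa(r)-1)\,dr. \tag{1}$$

### 2.2 Relevant prior work

We use four known results. The first connects the two Boolean problems.

**Theorem 2.1** ([Roh19]). *If Find-OV in $d$ dimensions can be solved with additive error $n/2$ in $T(n,d)$ time, then HS in $d$ dimensions can be solved in $O((T(n,d)+nd)\log n)$ time.*

The second is a Merlin–Arthur communication protocol, in which Bob holds $a\in\{0,1\}^d$ and Alice holds $b\in\{0,1\}^d$.

**Theorem 2.2** ([Rub18, Theorem 3.1]). *For every $T\in[2,d]$ there is a $\mathrm{poly}(d)$ time protocol of the following form. Merlin sends Alice $O(d\log T/T)$ bits. Alice and Bob then toss $O(\log d)$ shared coins, Bob sends Alice $O(T\log T)$ bits, and Alice accepts or rejects. If $a\cdot b=0$, some message of Merlin makes Alice always accept. Otherwise she accepts with probability at most $1/2$, whatever Merlin sends.*

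The third is locality-sensitive hashing with approximation factor $2$, in a weakened form.

**Theorem 2.3** ([IM98, AI08]). *Given $R>0$ and at most $n$ points in $O(\log n)$ dimensions, one can sample $O(\sqrt n)$ partitions of the points in $O(n^{3/2})$ time with two properties. With high probability, every pair at distance at most $R$ shares a part in some partition. In expectation, pairs at distance more than $2R$ share a part $O(n^{3/2})$ times in total.*

The last is one half of the analyst's traveling salesman theorem of Jones and Okikiolu, in the dimension-free form due to Schul. A complete proof is given by Badger and McCurdy [BM22]. For a closed ball $Q$ meeting $P$, define

$$\beta(Q)=\inf_{\text{lines }L}\ \max_{p\in P\cap Q}\frac{\mathrm{dist}(p,L)}{\mathrm{diam}\,Q}.$$

**Theorem 2.4** ([Sch07, BM22]). *Let $P\subset\mathbb{R}^d$ be finite and let $\alpha>1$. For $i\in\mathbb{Z}$, let $Y_i$ be a maximal subset of $P$ with pairwise distances at least $2^{-i}$, chosen so that $Y_i\subseteq Y_{i+1}$. Let $Q_{i,y}$ be the ball with center $y$ and radius $\alpha2^{-i}$. Then*

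$$\sum_{i\in\mathbb{Z}}\sum_{y\in Y_i}\beta(Q_{i,y})^2\,\mathrm{diam}\,Q_{i,y}\le C_\alpha\,\mathrm{MST}(P),$$

*where $C_\alpha$ depends only on $\alpha$.*

The cited theorem bounds this sum in terms of the length of any rectifiable curve containing $P$. We have applied it to the union of the segments of an optimal tree.

## 3 Approximate MST under the Hitting Set Conjecture

Since the length of the tree is easy to estimate, the reduction has to read its answer from the edges. We represent $B$ by a set of *sites*, and each $a\in A$ by many *copies* whose nearest sites encode partners of $a$.

Two things could let a tree avoid the edges from copies to their nearest sites. Copies could attach cheaply to one another, which we prevent by appending a different codeword to each copy. (Codewords are used to separate points on the same side in the closest pair lower bounds of [KM19].) Also, the cost of connecting the sites could hide many poor choices, which we prevent by making copies far more numerous than sites.

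We first need to express orthogonality through distances. An *encoding* of $(A,B)$ with dimension $D$, gap $\theta>0$ and hint set $M$ consists of vectors $f(a),g_\mu(b)\in\{0,1\}^D$, for $a\in A$, $b\in B$ and $\mu\in M$, and a number $\tau\in[0,(1-\theta)D]$, such that:

- $\|f(a)-g_\mu(b)\|^2\ge\tau$ for all $a,b,\mu$;
- if $a\cdot b=0$, then $\|f(a)-g_\mu(b)\|^2=\tau$ for some $\mu$;
- if $a\cdot b\ne0$, then $\|f(a)-g_\mu(b)\|^2\ge\tau+\theta D$ for all $\mu$.

Part (a) of the next lemma is standard. Part (b) is Rubinstein's embedding [Rub18], with the coins subsampled.

**Lemma 3.1.** *Let $A,B$ be lists of $n$ vectors in $\{0,1\}^d$.*

*(a) An encoding with $D=3d$, $\theta=2/(3d)$ and $|M|=1$ can be computed in $O(nd)$ time.*

*(b) For all constants $c,\gamma>0$ there is a constant $\theta>0$ for which the following holds. If $d=c\log n$, then an encoding with gap $\theta$, $D=O(\log n)$ and $|M|\le n^\gamma$ can be computed with high probability in $\tilde O(n^{1+\gamma})$ time.*

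*Proof.* For (a), take $f(a)=(a,\mathbf 1-a,\mathbf 0)$ and $g(b)=(\mathbf 1-b,\mathbf 1,b)$. Then $\|f(a)-g(b)\|^2=d+2\,a\cdot b$, so $\tau=d$ works.

For (b), apply Theorem 2.2 with a constant $T$ so large that Merlin sends at most $\gamma\log n$ bits. Let $M$ be the set of his messages, and let $q$ be the constant number of possible messages of Bob. Sample $m=\Theta(\log n)$ independent outcomes of the coins.

Index $qm$ coordinates by pairs $(i,z)$, where $i\le m$ and $z$ is a message of Bob. The vector $f(a)$ has a one at $(i,z)$ if Bob sends $z$ on input $a$ and the $i$th outcome. The vector $g_\mu(b)$ has a one at $(i,z)$ if Alice accepts $z$ given $b$, $\mu$ and the $i$th outcome. Extend $f(a)$ by $qm$ zeros and extend $g_\mu(b)$ by its complement, so that $D=2qm$.

The two vectors have $m$ and $qm$ ones respectively. If Alice accepts on $s$ of the $m$ outcomes, then

$$\|f(a)-g_\mu(b)\|^2=(q+1)m-2s.$$

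For an orthogonal pair, some $\mu$ gives $s=m$. For any other pair and any $\mu$, Hoeffding's inequality gives $s\le3m/4$ except with probability $e^{-m/8}$. After a union bound, we may take $\tau=(q-1)m$ and $\theta=1/(4q)$. ∎

We now give the reduction to MST.

**Theorem 3.2.** *Suppose we are given an encoding of $(A,B)$ with dimension $D$, gap $\theta$ and hint set $M$. Then Find-OV with additive error $n/2$ reduces, with high probability, to finding one $(1+\theta/64)$-approximate MST of $N=O(n|M|/\theta)$ Boolean points in $O(D+\log N)$ dimensions. The reduction takes time nearly linear in the total size of $A$, $B$ and these points.*

*Proof.* Put $k=\lceil16|M|/\theta\rceil$. Repeating all coordinates of the encoding preserves $\theta$, so we may assume that $D$ is at least a large constant times $\log(kn)$.

Choose $kn$ random words of length $2D$ over an alphabet of size $8$. By Hoeffding's inequality, with high probability every two agree in at most a quarter of their positions. Replace each letter by its indicator vector. This gives $kn$ *tags* in $\{0,1\}^{16D}$, each of squared norm $2D$, with pairwise squared distances at least $3D$.

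The point set $P$ consists of:

- $k$ *copies* $(f(a),z)$ of each $a\in A$, with a different tag $z$ for each of the $kn$ copies;
- a *site* $(g_\mu(b),\mathbf 0)$, labeled $b$, for each $b\in B$ and $\mu\in M$.

If several sites coincide, we keep one of them. Squared distances are at most $D$ between two sites, at most $3D$ between a copy and a site, and at least $3D$ between two copies.

Let $\mathcal T$ be a $(1+\epsilon)$-approximate MST of $P$, where $\epsilon=\theta/64$, and root it at a site. We output $a$ if the parent of some copy of $a$ is a site whose label is orthogonal to $a$. Every output vector has a partner, so it remains to count the omissions.

For a copy $p$, let $\nu(p)$ be its distance to the nearest site and let $\ell(p)$ be its distance to its parent. Then $\ell(p)\ge\nu(p)$, since no other copy is closer to $p$ than a site is. Joining each copy to its nearest site and connecting the sites arbitrarily shows that

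$$\mathrm{MST}(P)\le\sum_p\nu(p)+|M|n\sqrt D\le4kn\sqrt D.$$

Different copies have different parent edges, so $\sum_p\ell(p)\le(1+\epsilon)\mathrm{MST}(P)$. Hence

$$\sum_p\big(\ell(p)-\nu(p)\big)\le|M|n\sqrt D+4\epsilon kn\sqrt D\le\frac{\theta kn\sqrt D}{8}. \tag{2}$$

Now suppose that $a$ has a partner but is not output, and let $p$ be a copy of $a$. Then $\nu(p)^2=2D+\tau$. The parent of $p$ is either a site whose label is not orthogonal to $a$, or another copy. Since $\tau+\theta D\le D$, in both cases $\ell(p)^2\ge2D+\tau+\theta D$. Thus

$$\ell(p)-\nu(p)\ge\sqrt{2D+\tau+\theta D}-\sqrt{2D+\tau}\ge\frac{\theta D}{2\sqrt{3D}}\ge\frac{\theta\sqrt D}{4}.$$

Each omitted vector therefore contributes at least $\theta k\sqrt D/4$ to the left side of (2). It follows that at most $n/2$ vectors are omitted. ∎

The two lower bounds follow by combining these reductions.

**Corollary 3.3.** *For all constants $\delta\in(0,1)$ and $c>0$ there are constants $\epsilon,C>0$ for which the following holds. If a $(1+\epsilon)$-approximate MST in $\{0,1\}^{C\log n}$ can be found in $O(n^{2-\delta})$ time, then Find-OV in $c\log n$ dimensions can be solved with additive error $n/2$ in $O(n^{2-\delta/2})$ time.*

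*Proof.* Apply Lemma 3.1(b) with $\gamma=\delta/4$, and then Theorem 3.2. The MST instance has $O(n^{1+\delta/4})$ points in $O(\log n)$ dimensions, and $\epsilon=\theta/64$ is a constant. The running time follows from $(1+\delta/4)(2-\delta)<2-\delta/2$. ∎

*Proof of Theorem 1.1.* We may assume $\delta<1$. Choose $c$ so that HS in $c\log n$ dimensions has no $O(n^{2-\delta/3})$ time algorithm, and take $\epsilon,C$ from Corollary 3.3. By Theorem 2.1, an $O(n^{2-\delta})$ time MST algorithm would solve HS in $O(n^{2-\delta/2}\log n)$ time, a contradiction. ∎

*Proof of Theorem 1.2.* With the encoding of Lemma 3.1(a), Theorem 3.2 produces $O(nd)$ points in $O(d+\log n)$ dimensions, and $\epsilon=1/(96d)$. An $n^{2-\delta}\,\mathrm{poly}(d,1/\epsilon)$ time MST algorithm with $\delta<1$ would thus solve Find-OV with additive error $n/2$ in $n^{2-\delta}\,\mathrm{poly}(d,\log n)$ time. By Theorem 2.1 the same bound would hold for HS. ∎

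## 4 Approximate MST from Find-OV

Throughout this section we assume statement 3 of Theorem 1.3 with some fixed $\delta\le1/5$, and we call the assumed algorithm the *oracle*. Hidden constants may depend on the other constant parameters, but exponents will depend only on $\delta$.

The oracle is weak in three ways. It does not name partners. It may return nothing when at most half of the vectors have one. Finally, even if its error is reduced to a small constant fraction, the usual MST algorithm incurs that error at each of $\Theta(\log n)$ distance scales. We deal with these in order.

To find partners, we label $B$ in base $4$ and rule out one value of each digit. Three of the four choices preserve any given partner, which keeps the fraction of positive queries above one half.

**Lemma 4.1.** *Let $A,B$ be lists of at most $n$ vectors in $O(\log n)$ dimensions. In $\tilde O(n^{2-\delta})$ time one can output orthogonal pairs so that, if at least $9/10$ of the entries of $A$ have partners, at least $|A|/20$ of them receive one.*

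*Proof.* Label the entries of $B$ by distinct strings in $\{1,2,3,4\}^L$, where $L=\lceil\log_4n\rceil$. Say that $b$ *avoids* a string $s$ of length at most $L$ if its label differs from $s$ in every position of $s$. The condition "$a\cdot b=0$ and $b$ avoids $s$" is itself an orthogonality condition. It suffices to append $4L$ coordinates, holding the indicator vectors of the digits of $s$ and of the label. We can therefore give the oracle *queries* of the form $(a,s)$.

Each $a\in A$ keeps a string $s(a)$, initially empty, and is *finished* when $|s(a)|=L$. We maintain the invariant that if $a$ has a partner, then it has one that avoids $s(a)$.

In a round, every unfinished $a$ submits the four queries obtained by extending $s(a)$ by one digit. Every finished $a$ submits four dummy queries that have no partner, which takes one more coordinate. Repeat this list of $4|A|$ queries $\lceil n/|A|\rceil$ times, pad $B$ to the same length by repetition, and call the oracle. A query is *confirmed* if one of its repetitions is returned. Each $a$ with a confirmed query adopts the string of one such query, which preserves the invariant.

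By the error bound, at most $2|A|$ queries have a partner but are not confirmed. Suppose that at least $9/10$ of $A$ have partners and that fewer than $|A|/20$ entries are finished. Then at least $3\cdot\frac{17}{20}|A|$ queries have a partner, so at least $0.55|A|$ are confirmed. Hence more than $|A|/8$ strings grow.

The total length of the strings never exceeds $L|A|$, so after $8L$ rounds at least $|A|/20$ entries are finished. We stop at that point in any case. For each finished $a$, we test the at most $3^L=O(n^{0.8})$ entries of $B$ that avoid $s(a)$. The total time is $\tilde O(n^{2-\delta}+n^{1.8})$. ∎

To reduce the error, we merge several vectors into one that has a partner whenever any of them does.

**Lemma 4.2.** *Let $\eta>0$ be a constant, and let $A,B$ be as in Lemma 4.1. In $\tilde O(n^{2-\delta})$ time one can find partners for all but $\eta|A|$ of the entries of $A$ that have one.*

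*Proof.* Put $k=\lceil3/\eta\rceil$. Let $B'$ contain, for each $b\in B$ and $j\le k$, the vector with $k$ blocks that has $b$ in block $j$ and zeros elsewhere. A concatenation $(a_1,\dots,a_k)$ is orthogonal to this vector exactly when $a_j\cdot b=0$.

Let $U$ consist of the entries of $A$ for which no partner is yet known. In a round, choose independent random permutations $\pi_1,\dots,\pi_k$ of $U$. Apply Lemma 4.1 to $B'$ and the concatenations $(\pi_1(a),\dots,\pi_k(a))$ for $a\in U$.

Suppose that more than $\eta|A|$ entries of $U$ have partners. Each concatenation then lacks a partner with probability at most $(1-\eta)^k<1/20$. By Markov's inequality, the condition of Lemma 4.1 holds with probability at least $1/2$. When it holds, at least $|U|/20$ concatenations receive partners. Each entry occurs in at most $k$ concatenations, so at least $\eta|A|/(20k)$ entries leave $U$.

This can happen only a constant number of times. Hence $O(\log n)$ rounds suffice with high probability. ∎

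Next we transfer this guarantee to Euclidean space. The passage from distances to orthogonality, by hashing and then enumerating blocks, follows Chen and Williams [CW19].

**Lemma 4.3.** *Let $\epsilon,\eta>0$ be constants and let $R>0$. Let $X$ be a set of at most $n$ colored points in $O(\log n)$ dimensions. In $\tilde O(n^{2-\delta/2})$ time one can output pairs of differently colored points at distance at most $(1+\epsilon)R$, with the following guarantee. Among the points that have a differently colored point within distance $R$, all but $\eta|X|$ occur in an output pair.*

*Proof.* Take a standard Gaussian vector $w$ and a uniform $\xi\in[0,1]$. Place $x$ in bucket $\lfloor w\cdot x/R+\xi\rfloor$, and give each bucket an independent random bit. Two points at distance $sR$ share a bucket with probability $\mathbb E\max(0,1-s|Z|)$, where $Z$ is standard normal. This is strictly decreasing in $s$.

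With $m=O(\log n)$ independent repetitions we obtain strings $h(x)\in\{0,1\}^m$ and a threshold $\tau$. With high probability, the Hamming distance between $h(x)$ and $h(y)$ is at most $\tau$ whenever $\|x-y\|\le R$, and exceeds $\tau$ whenever $\|x-y\|>(1+\epsilon)R$.

Split the strings into blocks of constant length $\ell$, padding if necessary, and write colors with $\lceil\log n\rceil$ bits. A *hint* consists of a bit position $e$ and integers $\mu_i\in[0,\ell]$, one per block, with sum at most $\tau$. There are at most $(\ell+1)^{\lceil m/\ell\rceil}\lceil\log n\rceil$ hints, which is $O(n^{\delta/4})$ when $\ell$ is large enough.

We use one coordinate $(i,z)$ for each block $i$ and each $z\in\{0,1\}^\ell$. We also use one coordinate for each color bit position and each value of that bit. This makes $O(\log n)$ coordinates. Define:

- $u(x)$, with ones at the coordinates describing the blocks of $h(x)$ and the color bits of $x$;
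- $v_{\mu,e}(y)$, with a one at $(i,z)$ if the Hamming distance from $z$ to block $i$ of $h(y)$ is not $\mu_i$, and a one at the coordinate describing color bit $e$ of $y$.

Then $u(x)\cdot v_{\mu,e}(y)=0$ exactly when the block distances between $h(x)$ and $h(y)$ equal $\mu$ and the colors differ in bit $e$. So every orthogonal pair yields an allowed output pair. Conversely, every differently colored pair within distance $R$ is orthogonal for some hint.

Apply Lemma 4.2 to the $|X|$ vectors $u(x)$ and the $O(n^{1+\delta/4})$ vectors $v_{\mu,e}(y)$. The time bound follows from $(1+\delta/4)(2-\delta)<2-\delta/2$. ∎

It remains to control the error across scales. At scale $r$ we will work with a net of the input at resolution $\epsilon r$, and each missed connection costs about $r$. The net may have on the order of $\mathrm{MST}(P)/(\epsilon r)$ points at every scale. Applying Lemma 4.3 to whole nets would therefore call for $\eta=O(1/\log n)$, and Lemma 4.2 would then need $\Omega(\log^2n)$ dimensions, which the oracle does not support.

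We instead apply Lemma 4.3 only to *crowded* net points, those with many other net points nearby. Ordinary hashing handles the rest.

**Lemma 4.4.** *Let $X$ be a set of at most $n$ points in $O(\log n)$ dimensions, let $R>0$, and let $K$ be a constant. Each of the following can be computed in $\tilde O(n^{3/2})$ time.*

*(a) A subset of $X$ with pairwise distances greater than $R$, together with a representative in this subset within distance $2R$ of each point of $X$.*

*(b) For each $x\in X$, either $K$ points of $X$ within distance $2R$ of $x$, or all points of $X$ within distance $R$ of $x$.*

*Proof.* Take the partitions of Theorem 2.3.

For (a), process the points in order. Compare $x$ with the already selected points that share a part with it, and stop at the first one within distance $2R$. That point represents $x$. If there is none, select $x$.

For (b), compare $x$ with the points that share a part with it, and stop if $K$ distinct points within distance $2R$ have been seen. If the scan ends first, it has seen every point within distance $R$.

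Both procedures make $O(K)$ comparisons per point and partition, apart from comparisons between points more than $2R$ apart. Their expected time is thus $\tilde O(n^{3/2})$. Restarting any run that exceeds twice this bound gives the claim with high probability. ∎

A crowded neighborhood cannot lie close to a line. Theorem 2.4 therefore bounds the total weight of the crowded points with no dependence on the number of scales.

**Lemma 4.5.** *Let $\epsilon\in(0,1/4]$, let $K=\lceil17/\epsilon\rceil$, and let $r_j=(1+\epsilon)^jr_0$ for some $r_0>0$. Let $C_j\subseteq X_j\subseteq P$. Suppose that the points of $X_j$ are more than $\epsilon r_j$ apart, and that each point of $C_j$ has at least $K$ points of $X_j$ within distance $4r_j$. Then*

$$\sum_jr_j|C_j|\le\Lambda\cdot\mathrm{MST}(P),$$

*where $\Lambda\ge1$ depends only on $\epsilon$.*

*Proof.* Apply Theorem 2.4 with $\alpha=17/\epsilon$. Fix $j$, and let $i$ be the integer with $\epsilon r_j/4<2^{-i}\le\epsilon r_j/2$. By maximality of $Y_i$, each $x\in C_j$ is within distance $2^{-i}$ of some $y(x)\in Y_i$. The map $x\mapsto y(x)$ is injective, since points of $C_j$ are more than $2\cdot2^{-i}$ apart.

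We have $2^{-i}+4r_j\le\alpha2^{-i}$, so the ball $Q=Q_{i,y(x)}$ contains $K$ points of $X_j$ that are within distance $4r_j$ of $x$. Suppose all of them were within distance $\epsilon r_j/4$ of a line. Their projections to that line would be at least $\epsilon r_j/2$ apart and would lie in an interval of length $8r_j$. This gives $K\le16/\epsilon+1$, which is false. Hence

$$\beta(Q)\ge\frac{\epsilon r_j/4}{2\alpha2^{-i}}\ge\frac1{4\alpha}.$$

Since also $\mathrm{diam}\,Q\ge r_j$, we obtain

$$r_j|C_j|\le16\alpha^2\sum_{y\in Y_i}\beta(Q_{i,y})^2\,\mathrm{diam}\,Q_{i,y}.$$

Each $i$ arises from $O(1/\epsilon)$ values of $j$. Summing over $j$ completes the proof. ∎

We can now describe the MST algorithm.

**Theorem 4.6.** *Under the assumption of this section, for every constant $\epsilon>0$, a $(1+\epsilon)$-approximate MST of $n$ points in $\mathbb{R}^d$ can be found in $O(nd\log n)+\tilde O(n^{2-\delta/2})$ time.*

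*Proof.* It suffices to achieve ratio $1+O(\epsilon)$ for $\epsilon\le1/4$. After a Johnson–Lindenstrauss projection, which takes $O(nd\log n)$ time, we may assume that $d=O(\log n)$. Take $K$ and $\Lambda$ from Lemma 4.5 and put $\eta=1/(2\Lambda)$.

Let $\Delta$ be the largest distance from one fixed point of $P$, so that $\Delta\le\mathrm{MST}(P)$ and $\mathrm{diam}\,P\le2\Delta$. Set

$$r_j=(1+\epsilon)^j\,\epsilon\Delta/n,\qquad R_j=(1+4\epsilon)r_j,$$

and let $J=O(\log n)$ be the first index with $\epsilon r_J\ge2\Delta$.

We grow a forest $F$ on $P$, initially without edges. To *offer* an edge is to add it to $F$ if it joins two components. For $j=0,\dots,J$, perform the following steps.

1. Apply Lemma 4.4(a) to $P$ with radius $\epsilon r_j$, obtaining a subset $X_j$. Offer the edge from each point to its representative.
2. Apply Lemma 4.4(b) to $X_j$ with radius $R_j$. Let $C_j$ be the set of points for which $K$ nearby points are returned. For each other $x\in X_j$, offer its edges to all points of $X_j$ within distance $R_j$.
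3. Repeat $\lceil2/\eta\rceil$ times: color $C_j$ by the current components of $F$, apply Lemma 4.3 to $C_j$ with radius $R_j$, and offer the returned pairs.

This makes $O(\log n)$ calls to Lemmas 4.3 and 4.4, so the running time is as claimed. The set $X_J$ has one point, so $F$ ends as a spanning tree.

Let $n_j$ be the number of components of $F$ after scale $j$, and let $n_{-1}=n$. We claim that

$$n_j\le\kappa(r_j)+2\eta|C_j|. \tag{3}$$

Call a component *open* if it contains a point of $C_j$ within distance $R_j$ of a point of $C_j$ in another component. Merging components cannot increase the number of open ones.

Suppose that more than $2\eta|C_j|$ components are open at the start of a repetition of step 3. By Lemma 4.3, more than $\eta|C_j|$ of them contain an endpoint of a returned pair. The number of components meeting $C_j$ then drops by more than $\eta|C_j|/2$. That number starts at most $|C_j|$, so such a drop happens fewer than $2/\eta$ times. Thus at most $2\eta|C_j|$ components are open after step 3.

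Now consider a component that is not open. Let $p$ belong to it, and let $q\in P$ satisfy $\|p-q\|\le r_j$. The representatives $x,y$ of $p,q$ satisfy $\|x-y\|\le R_j$, and step 1 connected $p$ to $x$ and $q$ to $y$. If $x$ or $y$ lies outside $C_j$, then step 2 connected them. Otherwise they are connected because the component is not open. So every component that is not open is a union of components of $G(r_j)$, and there are at most $\kappa(r_j)$ of these. This proves (3).

Every edge offered at scale $j$ has length at most $(1+\epsilon)R_j\le(1+6\epsilon)r_j$. The length of the final tree is therefore at most $1+6\epsilon$ times

$$\sum_{j=0}^Jr_j(n_{j-1}-n_j)=r_0(n-1)+\sum_{j=0}^{J-1}\epsilon r_j(n_j-1).$$

By (3), this is at most

$$\epsilon\Delta+\sum_j\epsilon r_j\big(\kappa(r_j)-1\big)+2\epsilon\eta\sum_jr_j|C_j|.$$

The first term is at most $\epsilon\,\mathrm{MST}(P)$. The second is at most $(1+\epsilon)\mathrm{MST}(P)$, by restricting the integral in (1) to the disjoint intervals $(r_j/(1+\epsilon),r_j]$. Since $2R_j\le4r_j$, Lemma 4.5 bounds the third by $\epsilon\,\mathrm{MST}(P)$. The approximation ratio is at most $(1+6\epsilon)(1+3\epsilon)$. ∎

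*Proof of Theorem 1.3.* Statement 1 contains statement 2 as a special case. Statement 2 implies statement 3 by Corollary 3.3, and statement 3 implies statement 1 by Theorem 4.6. ∎
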